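\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\TL}{\operatorname{TL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
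\newcommand{\B}{\operatorname{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}
\title[Strictly outer actions of $SU_q(2)$ on injective factors]{Strictly outer actions of $SU_q(2)$ on injective factors and the index of hyperfinite subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We show that $SU_q(2)$, $0<|q|<1$, acts strictly outerly on the injective III$_1$ factor whenever $|q+q^{-1}|$ is the norm of a possibly infinite graph, in particular whenever $q^2 \leq (\sqrt5-1)/2$. For these $q$, we determine the Powers factors that carry such an action. We prove that every square norm of a graph exceeding $4$, in particular every real number $\geq 2+\sqrt5$, is the index of an irreducible subfactor of the hyperfinite II$_1$ factor with Temperley-Lieb-Jones standard invariant. A conjecture of Popa predicts that no other values occur.
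\end{abstract}

\maketitle

\section{Introduction}

A quantum group is fully visible as a symmetry of a factor when its action is \emph{strictly outer}, meaning that the factor is irreducible in the crossed product. For compact quantum groups, these are the minimal actions. Ueda \cite{U} produced them by free products. Vaes \cite{V2} then proved that a single free Araki-Woods factor of type III$_1$ carries a strictly outer action of each locally compact quantum group, and he determined when a factor of type III$_\lambda$ can be used instead.

None of these factors is injective, and one would like to know when they can be replaced by injective ones. It is shown in \cite{V2} that the dual quantum group must then be amenable, and that this suffices for compact Kac algebras. The basic example outside that class is $SU_q(2)$. Its dual is amenable, but its product type actions are never minimal, by Izumi's work \cite{Iz}. Moreover, by Proposition 7.4 of \cite{V2}, a strictly outer action of $SU_q(2)$ on an injective factor yields an irreducible subfactor of the hyperfinite II$_1$ factor $\cR$ with index $(q+q^{-1})^2$.

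This leads to Jones' problem \cite{J1} of finding the indices of the irreducible subfactors of $\cR$. Without hyperfiniteness, all values above $4$ occur \cite{P1}. For $\cR$, Popa conjectures that the index is always the square norm of a graph, and he proves this for weakly amenable subfactors \cite{P2}. The set $\bE^2$ of square norms of graphs consists of the half line $[2+\sqrt5,\infty)$ and a closed countable set below it.

On the existence side, there are the subfactors of finite depth, the commuting squares of Ocneanu, Haagerup and Schou (see \cite{Sc}), Bisch's example of index $9/2$ \cite{Bi} and the examples of Bisch and C\'aceres \cite{BC}; see \cite{NP} for a recent study of commuting square subfactors. The result closest to ours is due to Kitamura \cite{Ki}. He realizes every integer index $\geq 4$ with Temperley-Lieb-Jones standard invariant. He also constructs minimal actions of $SU_q(2)$ on the injective III$_1$ factor when $q+q^{-1}$ is a negative or an even integer. All these constructions together reach only countably many values of the index.

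Below, we realize all the values that Popa's conjecture allows. \emph{Every $d^2 \in \bE^2$ with $d>2$ is the index of an irreducible subfactor of $\cR$} with Temperley-Lieb-Jones standard invariant (Theorem \ref{thm.subfactor}). \emph{Whenever $(q+q^{-1})^2 \in \bE^2$, the quantum group $SU_q(2)$ acts strictly outerly on the injective III$_1$ factor}, and on every injective III$_\lambda$ factor, $0<\lambda<1$, that its $T$ invariant permits (Theorem \ref{thm.action}). We do not prove Popa's conjecture, so the values in $(4,2+\sqrt5) \setminus \bE^2$ remain undecided.

The construction is an infinite tensor product, modelled on Proposition 6.4 of \cite{V2} and on the passage from a biunitary connection to a subfactor. It needs only approximate connections with summable errors. So, it suffices to find one sufficiently mixing connection on a graph of norm $d$ with coefficients in the ultrapower $\cR^\omega$. This is a groupoid analogue of the Connes embedding property of $O_N^+$, proved for $N \geq 4$ by Brannan, Collins and Vergnioux \cite{BCV} by means of quantum subgroups. A general graph offers no such subgroups.

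We use a variational argument instead. Among the unitaries whose distribution has the full quantum symmetry, we minimize the failure to be a connection. Free circular perturbations give a second variation inequality (Section \ref{sec.variation}). An index argument supplies test vectors (Section \ref{sec.vectors}), and on these the inequality forces the minimum to vanish (Section \ref{sec.existence}). The strategy was suggested by the instability theorems for Yang-Mills fields \cite{BL}, by the Vafa-Witten bounds for Dirac operators \cite{VW} and by Hessian descent for random quadratic equations \cite{MS}. No result of these three papers is used.

\section{Preliminaries}

We follow \cite{V1,V2} for actions of quantum groups, and quote \cite{V2} with the numbering of its arXiv version. An action $\al$ on $N$ is \emph{minimal} if it is faithful and $N \cap (N^\al)' = \C$. Minimal actions are strictly outer (\cite{V1}, Proposition 6.2).

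We call a II$_1$ factor \emph{embeddable} if it has separable predual and embeds in $\cR^\omega$. This class is stable under amplifications, free products and passage to separable II$_1$ subfactors of ultraproducts.

Fix $0<q<1$. Negative values of $q$ appear only in Theorem \ref{thm.action}. Put
$$d = q+q^{-1} \quad\text{and}\quad d_m = \frac{q^{-m-1}-q^{m+1}}{q^{-1}-q} \; , \quad\text{so that}\quad d_{m-1}d_{m+1} = d_m^2-1 \; .$$
The letters $r,s$ always denote signs $\pm 1$. The letters $c,C$ denote positive constants that depend only on $q$ and may change from line to line. We omit the symbol $\ot$ between objects of a category.

The tensor powers of the fundamental corepresentation $X$ of $SU_q(2)$ form the Temperley-Lieb category $\TL$, see \cite{NT}. Its morphism spaces $\TL(k,l) = \Hom(X^k,X^l)$ are generated by $R \in \TL(0,2)$, subject to
\begin{equation}\label{eq.TL}
R^*R = d \quad\text{and}\quad (R^* \ot 1)(1 \ot R) = -1 \; .
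\end{equation}
Let $H_m \subset X^m$ be the range of the Jones-Wenzl projection $p_m$. The $H_m$ are the irreducible objects and $H_m$ has dimension $d_m$. We decompose $H_mX$ and $XH_m$ by the isometries
$$v_m^s : H_{m+s} \to H_mX \quad\text{and}\quad w_m^s : H_{m+s} \to XH_m \; ,$$
where $v_m^+$ and $w_m^+$ are the inclusions and, for $m \geq 1$,
$$v_m^- = \sqrt{\tfrac{d_{m-1}}{d_m}}\,(p_m \ot 1)(1 \ot R) \; , \qquad w_m^- = \sqrt{\tfrac{d_{m-1}}{d_m}}\,(1 \ot p_m)(R \ot 1) \; .$$
From the definitions and \eqref{eq.TL}, we get
\begin{equation}\label{eq.bend}
(v_m^{s*} \ot 1)(1 \ot R) = s\sqrt{\tfrac{d_{m+s}}{d_m}}\, v_{m+s}^{-s} \; , \qquad (1 \ot w_m^{s*})(R \ot 1) = s\sqrt{\tfrac{d_{m+s}}{d_m}}\, w_{m+s}^{-s} \; .
\end{equation}

\begin{lemma}\label{lem.recouple}
Whenever they are defined, the isometries $(w_m^r \ot 1)v_{m+r}^s$ and $(1 \ot v_m^s)w_{m+s}^r$ from $H_{m+r+s}$ to $XH_mX$ are equal if $r=s$, and at distance at most $2/d_m$ if $r=-s$.
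\end{lemma}
\begin{proof}
For $r=s=1$, both are the inclusion. For $r=s=-1$, both equal $\sqrt{d_{m-2}/d_m}\,(1 \ot p_m \ot 1)(R \ot p_{m-2} \ot R)$. For $r=1$ and $s=-1$, their inner product is
$$\sqrt{\tfrac{d_{m-1}}{d_{m+1}}}\,(p_m \ot R^*)(p_{m+1} \ot 1)(p_m \ot R) = \frac{\sqrt{d_{m-1}d_{m+1}}}{d_m} = \sqrt{1-d_m^{-2}} \; .$$
The last case is the mirror image of this one.
\end{proof}

Graphs may have multiple edges. Let $\bE$ be the closure of the set of norms of adjacency matrices of finite graphs. It contains the norm of every graph of bounded degree, and it contains $[\sqrt{2+\sqrt5},\infty)$ by Shearer's theorem \cite{She}. We need a square summable eigenvector. The trees in the last part of the next proof are Shearer's.

\begin{lemma}\label{lem.graph}
If $d \in \bE$, there is a countable, locally finite, bipartite graph whose adjacency matrix has a strictly positive eigenvector $(\mu_i)$ with eigenvalue $d$ and $\sum_i \mu_i^2=1$.
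\end{lemma}
\begin{proof}
If $d$ is the norm of a finite graph, take the Perron-Frobenius vector of a component of norm $d$ and pass to the bipartite double.

By Hoffman's theorem \cite{Ho}, the limit points of $\bE$ in $(2,\sqrt{2+\sqrt5}]$ are the norms of the stars with three arms of lengths $1,n,\infty$, for $2 \leq n \leq \infty$. These stars have essential spectrum $[-2,2]$. So their norm is an eigenvalue, with a strictly positive eigenvector.

Finally, let $d^2>2+\sqrt5$. This means that $q^4+q^2<1$, which is equivalent to each of the inequalities
$$q+d^{-1}<q^{-1} \quad\text{and}\quad c_0 := 2(q+d^{-1})^{-1}-(d-d^{-1})>0 \; .$$
Put $x_0=d$. Inductively, let $k_n \geq 0$ be the integer for which $t_n := x_n-k_n/d$ lies in $[q,q+d^{-1})$, and put $x_{n+1}=d-1/t_n \geq q$. Attach $k_n \leq d^2$ leaves to the vertex $n$ of the ray $0,1,2,\ldots$. We get an eigenvector by putting $\mu_0=1$, $\mu_{n+1}=t_n\mu_n$ and giving the leaves at $n$ the value $\mu_n/d$.

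Let $h(t)=(t-q)(q^{-1}-t)$ and $G_n=\mu_n^2h(t_n) \geq 0$. Since $h(d-t)=h(t)=t^2h(1/t)$, we have $G_{n-1}=\mu_n^2h(x_n)$ for $n \geq 1$. Hence,
$$G_{n-1}-G_n = \mu_n^2\,(x_n-t_n)(d-x_n-t_n) \; .$$
This is zero if $k_n=0$ and at least $c_0\mu_n^2/d$ otherwise. So, $\mu$ is square summable on $I=\{0\} \cup \{n \mid k_n \geq 1\}$. Outside $I$, we have $\mu_{n-1}+\mu_{n+1}=d\mu_n$. If $I$ is finite, then $t_n=q$ for $n \geq \max I$, because otherwise $t_n \to q^{-1}$. In all cases, the maximum principle gives $\mu_n \leq \sum_{j \in I}q^{|n-j|}\mu_j$. Therefore, $\mu$ is square summable.
\end{proof}

\emph{From now on, we assume that $d \in \bE$ and we fix such a graph and such a vector $\mu$.}

Let $P$ be $\C$ or a II$_1$ factor. The objects of the category $\cG(P)$ are the families $L=(L_{ij})$ of right Hilbert $P$-modules, indexed by pairs of vertices. The morphisms are the bounded families of $P$-linear maps. We write
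$$\Tr(T)=\sum_{i,j}\mu_i\mu_j\Tr_P(T_{ij}) \; , \qquad \dim L=\Tr(1_L) \; , \qquad \|T\|_p=\Tr(|T|^p)^{1/p} \; .$$
The product of $L \in \cG(P)$ and $L' \in \cG(P')$ is the object of $\cG(P \ot P')$ given by $(LL')_{ij}=\bigoplus_{j'} L_{ij'} \ot L'_{j'j}$.

We realize $\TL$ inside $\cG(\C)$ as in \cite{J2,DY}. The edges from $i$ to $j$ form an orthonormal basis of $X_{ij}$, and
$$R_{ii} = \pm\sum_j \sum_{e : i \to j}\sqrt{\mu_j/\mu_i}\; e \ot \overline{e} \; ,$$
where the sign is the parity of $i$. So, $\TL(k,l)$ is a finite-dimensional subspace of the space $\cS(k,l)$ of all morphisms $X^k \to X^l$ in $\cG(\C)$. The partial trace
$$\Tr_X(T)=(R^* \ot 1)(1 \ot T)(R \ot 1) \; , \quad T \in \End(XL) \; ,$$
preserves $\Tr$, and so does its mirror image on $\End(LX)$. Hence, Frobenius reciprocity is isometric for $\|\cdot\|_2$. In particular, for $T : XK \to KX$, the formula
$$T^c=-(R^* \ot 1_K \ot 1_X)(1_X \ot T^* \ot 1_X)(1_X \ot 1_K \ot R)$$
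defines an anti-linear involution that preserves $\|\cdot\|_2$. It satisfies $(1 \ot T^c)(R \ot 1)=(T^* \ot 1)(1 \ot R)$.

For a unitary $A : XK \to KX$, let $A^{(k)} : X^kK \to KX^k$ be its $k$-fold iterate. The last identity gives
\begin{equation}\label{eq.cup}
\|A^{(2)}(R \ot 1_K)-1_K \ot R\|_2=\|A-A^c\|_2 \; .
\end{equation}
We call $A$ a \emph{connection} if $A^c=A$. This is a self-dual form of Ocneanu's biunitarity.

A morphism $T : X^kLX^l \to X^{k'}LX^{l'}$ is a matrix whose rows and columns are indexed by pairs of paths, and whose entries are $P$-linear maps $L_{ij} \to L_{i'j'}$. We define a scalar matrix $E_L(T)$ by applying $(\mu_i\mu_j)^{-1}\Tr_P$ to the entries with $(i,j)=(i',j')$ and replacing the others by $0$. Elements of $\cS(k,k') \ot \cS(l,l')$ are matrices of the same shape. If $E_L(T)$ is a finite sum $\sum_\iota t_\iota \ot t'_\iota$, then
\begin{equation}\label{eq.slice}
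\Tr\bigl((t \ot 1_L \ot t')T\bigr)=\sum_\iota \Tr(tt_\iota)\Tr(t't'_\iota) \quad\text{for}\quad t \in \cS(k',k), \; t' \in \cS(l',l) \; .
\end{equation}

\begin{definition}
Let $P$ be embeddable and $K \in \cG(P)$ with $0<\dim K<\infty$. A \emph{system} on $K$ is a $^*$-subcategory $\cM$ of $\cG(P)$ with objects $X^kKX^l$ and weakly closed linear morphism spaces, which contains $\TL \ot 1_K \ot \TL$ and is stable under $T \mapsto 1_X \ot T$ and $T \mapsto T \ot 1_X$. We call $\cM$ \emph{invariant} if $E_K(T) \in \TL \ot \TL$ for all $T$ in $\cM$.
\end{definition}

We also regard the ranges of projections of $\cM$ as objects of $\cM$. If $\cM$ is invariant, then $E_L(\cM) \subset \TL \ot \TL$ for every object $L$ of $\cM$, because partial traces preserve $\TL$. So, $\cM$ restricts to an invariant system on $L \neq 0$. Taking $T=1_L$, we find that
\begin{equation}\label{eq.dim}
\dim_P L_{ij}=\mu_i\mu_j\dim L \; .
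\end{equation}
Conversely, if $K$ satisfies \eqref{eq.dim}, then $\TL \ot 1_K \ot \TL$ is an invariant system.

Invariant systems can be enlarged by circular elements. The construction is of the type used in \cite{GJS}.

\begin{lemma}\label{lem.circular}
Let $L_1,L_2$ be objects of an invariant system $\cM$ over $P$. Extend the coefficients to $P \star \mathcal{L}(\mathbb{F}_\infty)$ and let $E_P$ be the entrywise conditional expectation onto $P$. There is a morphism $S : L_2 \to L_1$ with the following properties.
\begin{enumerate}
\item The system generated by $\cM$ and $S$ is invariant.
\item $E_P$ annihilates the words in which $S$ and $S^*$ do not occur equally often. If $T$ belongs to $\cM$ and $E_{L_1}(T)=\sum t_\iota \ot t'_\iota$, then
$$E_P\bigl((1 \ot S^* \ot 1)\,T\,(1 \ot S \ot 1)\bigr)=\sum t_\iota \ot 1_{L_2} \ot t'_\iota \; .$$
The same holds with $(S,L_1)$ and $(S^*,L_2)$ interchanged.
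\item If $\dim L_1=\dim L_2$, the polar part of $S$ is unitary.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent $(L_1)_{ij}$ and $(L_2)_{ij}$ by projections $e_1,e_2 \in \operatorname{M}_n(P)$. Put $S_{ij}=(\mu_i\mu_j)^{-1/2}e_1Ze_2$, where the entries of the matrix $Z$ are $^*$-free standard circular elements of $\mathcal{L}(\mathbb{F}_\infty)$. We use new free generators for each $(i,j)$.

The element $n^{-1/2}Z$ is circular and $^*$-free from $\operatorname{M}_n(P)$, see \cite{VDN}. So, $\|e_1Ze_2\| \leq \Tr_P(e_1)^{1/2}+\Tr_P(e_2)^{1/2}$, and $e_1Ze_2$ has supports $e_1$ and $e_2$ when these projections have the same trace. By \eqref{eq.dim}, $S$ is bounded and c) holds.

The $S_{ij}$ form a $P$-valued circular family \cite{Shl} with covariance $E_P(Z^*xZ)=E_P(ZxZ^*)=\Tr_P(x)1$. This gives b). By the free Wick formula, $E_P$ of a word in $\cM$, $1 \ot S \ot 1$ and $1 \ot S^* \ot 1$ is a sum over non-crossing pairings, each term being computed by repeated use of b). So, it belongs to $\cM$. Since $E_K=E_KE_P$, we get a).
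\end{proof}

\section{Strictly outer actions of $SU_q(2)$ on injective factors}

Our main results rest on the following theorem, which is proved in Sections \ref{sec.variation}--\ref{sec.existence}.

\begin{theorem}\label{thm.connection}
There exist an embeddable II$_1$ factor $P$, an object $K \in \cG(P)$ with $\dim K=1$ and an invariant system on $K$ that contains a connection.
\end{theorem}

Suppose that $\dim_P K_{ij}=\mu_i\mu_j$. The maps $T \mapsto T \ot 1_K$ and $T \mapsto 1_K \ot T$ then preserve $\Tr$. The first one admits a trace preserving conditional expectation $E : \Hom(LK,L'K) \to \Hom(L,L')$. Its $(i,j)$-component is obtained by applying $(\mu_{j'}/\mu_j)\Tr_P$ to the factor $K_{jj'}$ and summing over $j'$. So, $E$ commutes with tensoring on the left. For a unitary $A : XK \to KX$, define
$$\Phi_A : \cS(k,l) \to \cS(k,l) : \Phi_A(t)=E\bigl(A^{(l)*}(1_K \ot t)A^{(k)}\bigr) \; .$$
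This map is contractive for the operator norm and for $\|\cdot\|_2$.

\begin{lemma}\label{lem.approx}
Let $K \in \cG(\cR)$ with $\dim_\cR K_{ij}=\mu_i\mu_j$. There are unitaries $A_n : XK \to KX$ such that $\|A_n-A_n^c\|_2 \leq 2^{-n}$ and
$$\operatorname{dist}_{\|\cdot\|_2}\bigl(\Phi_{A_n}(t),\TL(k,l)\bigr) \leq 2^{-n}\|t\| \quad\text{for all}\quad t \in \cS(k,l), \; k,l \leq n \; .$$
\end{lemma}
\begin{proof}
Let $A$ be the connection of Theorem \ref{thm.connection}. We first show that $\Phi_A$ takes values in $\TL$. By Frobenius reciprocity, every $t \in \cS(k,l)$ can be written as $(\operatorname{ev} \ot 1_{X^l})(1_{X^k} \ot \hat t)$, with $\operatorname{ev} \in \TL(2k,0)$ and $\hat t \in \cS(0,k+l)$. For $t' \in \cS(l,k)$, we get
$$\Tr(t'\Phi_A(t))=\Tr\bigl((t' \ot 1_K \ot \hat t)\,T\bigr) \; , \quad\text{where}\quad T=A^{(l)*}(1_K \ot \operatorname{ev} \ot 1)(A^{(k)} \ot 1) \; .$$
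Since $T$ belongs to an invariant system, \eqref{eq.slice} shows that this vanishes when $t'^*$ is orthogonal to $\TL(k,l)$. So, $\Phi_A(t) \in \TL(k,l)$.

Embed $P$ in $\cR^\omega$. By \eqref{eq.dim}, we may take $A$ to act on the given $K$, with coefficients extended to $\cR^\omega$. Each block $A_{ij}$ is a partial isometry between two constant projections of the same trace in a matrix algebra over $\cR^\omega$. Lifting all blocks, we get unitaries $A_n$ in $\cG(\cR)$. Since $\sum\mu_i^2<\infty$, we have $\|A_n-A_n^c\|_2 \to 0$ along $\omega$, and $\Phi_{A_n}(t) \to \Phi_A(t)$ weakly for every $t$. For the same reason, the unit ball of $\cS(k,l)$ is $\|\cdot\|_2$-compact. So, $\Phi_{A_n} \to \Phi_A$ in $\|\cdot\|_2$, uniformly on this ball. We pass to a subsequence.
\end{proof}

For endomorphisms $\rho,\rho'$ of $N$, we write $(\rho,\rho')=\{T \in N \mid T\rho(x)=\rho'(x)T \;\text{for all}\; x \in N\}$.

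\begin{proposition}\label{prop.functor}
There exist an injective II$_\infty$ factor $N$ with separable predual, an endomorphism $\rho$ of $N$ with $\Tr \circ \rho=d\Tr$ and linear bijections $F : \TL(k,l) \to (\rho^k,\rho^l)$ that preserve composition and adjoints and satisfy
$$F(1_X \ot t)=F(t) \quad\text{and}\quad F(t \ot 1_X)=\rho(F(t)) \; .$$
\end{proposition}
\begin{proof}
Take $K$ and $A_n$ as in Lemma \ref{lem.approx}, so that $K^n \in \cG(\cR^{\ot n})$. Define unitaries $U_n : XK^n \to K^nX$ by $U_0=1$ and $U_{n+1}=(1 \ot A_{n+1})(U_n \ot 1_K)$. Fix a vertex $o$. Define $Y \in \cG(\C)$ by $Y_{oj}=\ell^2(\N)$ for all $j$, and $Y_{ij}=0$ for $i \neq o$.

Let $\cD$ be the W$^*$-category with objects $YX^k$, whose morphisms from $Z$ to $Z'$ form the inductive limit, with respect to the trace, of the spaces $\Hom(ZK^n,Z'K^n)$ under $T \mapsto T \ot 1_K$. Put $N=\End_\cD(Y)$. It is generated by the increasing injective algebras $N_n=\End(YK^n)$, which are of type II$_\infty$ for $n \geq 1$. The formulas
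$$\rho(Z)=ZX \; , \qquad \rho(T)=(1_{Z'} \ot U_n^*)(T \ot 1_X)(1_Z \ot U_n) \quad\text{for}\quad T : ZK^n \to Z'K^n$$
are compatible with the inclusions and scale the trace by $d$. They define a normal endofunctor of $\cD$. All objects of $\cD$ are isomorphic to $Y$. So, $\rho$ may be viewed as an endomorphism of $N$, and natural transformations as intertwiners.

For $t \in \cS(k,l)$, put $F_n(t)=U_n^{(l)*}(1_{K^n} \ot t)U_n^{(k)}$. The maps $F_n$ preserve composition, adjoints and both norms. The morphisms $1_Z \ot F_n(t)$ intertwine $\rho^k(T)$ and $\rho^l(T)$ for all $T$ of level at most $n$. Further,
$$F_n(1_X \ot t)=1_X \ot F_n(t) \quad\text{and}\quad 1_Z \ot F_n(t \ot 1_X)=\rho(1_Z \ot F_n(t)) \; .$$
By \eqref{eq.cup}, $\|F_{n+1}(R)-F_n(R) \ot 1_K\|_2 \leq 2^{-n-1}$. If $p \in \End(Z)$ has finite rank, $\|p \ot T\|_2$ is bounded by a multiple of $\|T\|_2$. So, $1_Z \ot F_n(R)$ converges strongly$^*$. Since $R$ generates $\TL$, the same holds for $1_Z \ot F_n(t)$, $t \in \TL(k,l)$. The limits define injective maps $F$ with the stated algebraic properties.

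It remains to prove that $F$ is surjective. Let $T : YX^k \to YX^l$ in $\cD$ intertwine $\rho^k(x)$ and $\rho^l(x)$ for all $x \in N$. Let $T_n$ be its conditional expectation onto level $n$. Then $(1 \ot U_n^{(l)})T_n(1 \ot U_n^{(k)*})$ commutes with $N_n \ot 1$. Because $N_n$ is the product over all vertices $j$ of the factors $\End((YK^n)_{oj})$, we get
$$T_n=1_Y \ot F_n(t_n) \quad\text{with}\quad t_n \in \cS(k,l) \quad\text{and}\quad \|t_n\| \leq \|T\| \; .$$
The equality $T_n=E(T_{n+1})$ says that $t_n=\Phi_{A_{n+1}}(t_{n+1})$. By Lemma \ref{lem.approx}, a subsequence of $(t_n)$ converges in $\|\cdot\|_2$ to some $t \in \TL(k,l)$. Since $T_n \to T$ strongly, $T=F(t)$. The case $k=l=0$ shows that $N$ is a factor.
\end{proof}

\begin{theorem}\label{thm.subfactor}
Let $d \in \bE$ and $d>2$. The hyperfinite II$_1$ factor has an irreducible subfactor of index $d^2$ with Temperley-Lieb-Jones standard invariant. In particular, such a subfactor exists for every index in $[2+\sqrt5,\infty)$.
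\end{theorem}
\begin{proof}
In Proposition \ref{prop.functor}, $\rho$ is irreducible. By \eqref{eq.TL}, it is self-conjugate of dimension $d$. So, $\rho(N) \subset N$ is irreducible of index $d^2$, and its higher relative commutants are the algebras $(\rho^k,\rho^k)=\TL(k,k)$. For a non-zero finite projection $p \in N$, the inclusion $\rho(pNp) \subset \rho(p)N\rho(p)$ has the same index and standard invariant. Both algebras are injective II$_1$ factors, hence isomorphic to $\cR$ by \cite{C1}.
\end{proof}

\begin{theorem}\label{thm.action}
Let $0<|q|<1$ and suppose that $|q+q^{-1}| \in \bE$. This holds in particular if $q^2 \leq (\sqrt5-1)/2$.
\begin{enumerate}
\item $SU_q(2)$ acts strictly outerly on the injective factor of type III$_1$.
\item For $0<\lambda<1$, $SU_q(2)$ acts strictly outerly on the injective factor of type III$_\lambda$ if and only if $q^2 \in \lambda^\Z$.
\end{enumerate}
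\end{theorem}
\begin{proof}
a) Apply Proposition \ref{prop.functor} to $|q|$. If $q<0$, the sign in \eqref{eq.TL} has to be reversed. In that case, take by \cite{C2} an automorphism $\vartheta$ of $\cR$ and a unitary $u$ with $\vartheta^2=\Ad u$ and $\vartheta(u)=-u$. Replace $N$, $\rho$ and $F(R)$ by $N \ot \cR$, $\rho \ot \vartheta$ and $F(R) \ot u$. The dimensions of the intertwiner spaces do not change, so $F$ is again bijective.

We now pass from $F$ to an action in the standard way. Write $(M,\Delta)=SU_q(2)$. If a corepresentation $U$ is the range of a projection $p \in \TL(k,k)$, put $\rho_U=F(p)\rho^k(\cdot)$. Then $\rho_{UU'}=\rho_{U'}\rho_U$. Since $F(p)$ is infinite, there is a row $V_U$ of isometries in $N$, indexed by an orthonormal basis of $U$, with $V_U^*V_U=1$ and $V_UV_U^*=F(p)$. We choose these rows for the irreducible $U$ and extend them such that $F(t)V_U=V_{U'}t$ for every intertwiner $t : U \to U'$. The elements
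$$\be_U(x)=V_U^*\rho_U(x)V_U \quad\text{and}\quad \cU_{U,U'}=V_{U'}^*\,\rho_{U'}(V_U)^*\,V_{UU'}$$
are natural in $U,U'$. The $\cU_{U,U'}$ are unitary and
$$(\iota \ot \be_{U'})\be_U=\Ad\cU_{U,U'} \circ \be_{UU'} \; , \qquad \be_{U''}(\cU_{U,U'})\,\cU_{UU',U''}=\cU_{U',U''}\,\cU_{U,U'U''} \; .$$
So, $(\be,\cU)$ is a cocycle action of the dual discrete quantum group on $N$. The choice between a comultiplication and its opposite is immaterial here, since $SU_q(2)$ is isomorphic to its opposite.

By Section 1 of \cite{VV}, a unitary perturbation of $\be \ot \iota$ is an action on $\tilde N=N \ot \B(\ell^2(\N))$. Let $Q$ be the crossed product. The $U$-th Fourier coefficient of an element of $Q \cap \tilde N'$ consists of intertwiners between the identity and $\rho_U \ot \iota$. These vanish for every non-trivial irreducible $U$, so that $Q \cap \tilde N'=\C$. The dual action of $(M,\Delta)$ on $Q$ is faithful and has fixed point algebra $\tilde N$. Hence, it is minimal.

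By biduality (\cite{V1}, Section 2), $Q$ is the fixed point algebra of an action of the dual quantum group on $\B(L^2(M)) \ot \tilde N$. This dual has an invariant mean \cite{Ban}, which provides a norm one projection onto $Q$. So, $Q$ is injective. Tensoring with the trivial action on the injective III$_1$ factor $\cR_\infty$, we get a minimal action on $Q \ot \cR_\infty \cong \cR_\infty$.

b) Put $t_0=2\pi/|\log\lambda|$. The scaling group of $(M,\Delta)$ satisfies $\tau_{t_0}=\iota$ if and only if $|q|^{2\mathrm{i}t_0}=1$, that is, $q^2 \in \lambda^\Z$. Since $(M,\Delta)$ has no non-trivial group-like unitaries, this condition is necessary by Theorem 3.5.a) of \cite{V2}.

For the converse, we argue as in Theorem 3.6.c) of \cite{V2}. Take a faithful normal invariant state on $Q$ and a faithful normal state on $\cR_\infty$. Let $(\sigma_t)$ be the modular group of their tensor product. As $\tau_{t_0}=\iota$, the action commutes with $\sigma_{t_0}$. So, it extends to $(Q \ot \cR_\infty) \rtimes_{\sigma_{t_0}} \Z$, which is the injective III$_\lambda$ factor. The non-trivial modular automorphisms of $\cR_\infty$ are outer, so the relative commutant of $1 \ot \cR_\infty$ is $Q \ot 1$. It follows that the extended action is minimal.
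\end{proof}

\begin{remark}
If Popa's conjecture \cite{P2} holds, Theorem \ref{thm.subfactor} gives all the indices above $4$ of irreducible subfactors of $\cR$. By Proposition 7.4 of \cite{V2}, the hypothesis of Theorem \ref{thm.action} is then also necessary for a strictly outer action on any injective factor. Our construction needs the graph of Lemma \ref{lem.graph} and gives no information when $d \notin \bE$.
\end{remark}

\section{The second variation of the defect}\label{sec.variation}

Consider all unitaries $A : XK \to KX$ that belong to an invariant system, for varying $P$ and $K$. They exist by Lemma \ref{lem.circular}.c). We define the \emph{defect}
$$\dft(A)=\|A-A^c\|_2^2/\dim K \; .$$

\begin{lemma}
The infimum of the defect is attained, with $\dim K=1$.
\end{lemma}
\begin{proof}
Take a minimizing sequence $(P_n,K_n,A_n)$. Amplifying $P_n$, we may assume that $\dim K_n=1$. Then $(K_n)_{ij}$ is given by a projection of trace $\mu_i\mu_j$ in $P_n$, and $(A_n)_{ij}$ is a finite matrix over $P_n$ whose size does not depend on $n$. We obtain $K$ and a unitary $A$ over a separable subfactor of the ultraproduct of the $P_n$. By dominated convergence, $\dft(A)=\lim\dft(A_n)$. If $T$ is a word in $A$, $A^*$ and $\TL$, then $E_K(T)$ is an entrywise limit of elements of a finite-dimensional space $\TL(k,k') \ot \TL(l,l')$. So, $A$ generates an invariant system.
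\end{proof}

\emph{For the rest of the paper, we fix such a minimizer $A$, in an invariant system $\cM$ on $K$.} We have to prove that $\dft(A)=0$. Let $B_0$ be the endomorphism algebra of $K$ in $\cM$, with its tracial state $\tau=\Tr$. Put
$$a=A^{c*}A \quad\text{and}\quad D=\tfrac{1}{2d}\Tr_X\bigl((A-A^c)^*(A-A^c)\bigr) \in B_0 \; .$$

The form $B(V,V')=\Tr(V'^{c*}V)$ is bilinear and symmetric, and $\dft(A)=2d-2\re B(A,A)$. Let $x$ be a self-adjoint endomorphism of $XK$ in an invariant system containing $\cM$. Then
$$B(Ae^{\mathrm{i}tx},Ae^{\mathrm{i}tx})=B(A,A)+2\mathrm{i}t\Tr(ax)-t^2\bigl(\Tr(ax^2)+B(Ax,Ax)\bigr)+O(t^3) \; .$$
By minimality,
\begin{equation}\label{eq.second}
a=a^* \qquad\text{and}\qquad \Tr(ax^2)+\re B(Ax,Ax) \geq 0 \; .
\end{equation}

We shall turn \eqref{eq.second} into an inequality for a $2 \times 2$ matrix of operators. Put $K_{mn}=H_mKH_n$. It has dimension $d_md_n$ and we denote its identity by $1_{mn}$. Using $v_m^{-s}$ and $w_n^r$, we identify
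$$H_mXKH_n=\bigoplus_s K_{m-s,n} \quad\text{and}\quad H_mKXH_n=\bigoplus_r K_{m,n+r} \; .$$
For $T : XK \to KX$, let $T^{mn}_{rs} : K_{m-s,n} \to K_{m,n+r}$ be the entries of $1_{H_m} \ot T \ot 1_{H_n}$. Inserting \eqref{eq.bend} in the definition of $T^c$, we find that
\begin{equation}\label{eq.conj}
(T^c)^{mn}_{rs}=rs\,\sqrt{\frac{d_{m-s}\,d_{n+r}}{d_m\,d_n}}\;\bigl(T^{m-s,n+r}_{-r,-s}\bigr)^* \; .
\end{equation}

The object $\bigoplus_{m,n}K_{mn}$ is graded by $\Z^2$, and $A_{rs}=\bigoplus_{m,n}A^{mn}_{rs}$ is an operator of degree $(s,r)$ on it. Each $b \in B_0$ acts on it as $1 \ot b \ot 1$. Call a bounded homogeneous operator with blocks in $\cM$ \emph{negligible} if its blocks tend to zero in norm as $\min(m,n) \to \infty$. Let $\cB$ be the $^*$-algebra generated by the $A_{rs}$, by $B_0$ and by the negligible operators.

\begin{lemma}
For $T \in \cB$, the numbers $\varphi_{mn}(T)=\Tr(1_{mn}T1_{mn})/(d_md_n)$ converge as $m,n \to \infty$.
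\end{lemma}
\begin{proof}
We may assume that $T$ is a word in $B_0$, the $A_{rs}$ and their adjoints. By Lemma \ref{lem.recouple}, the isometries $w_m^+ \ot 1 : K_{m+1,n} \to XK_{mn}$ intertwine each letter with its amplification by $1_X$ up to $O(q^m)$ in norm, uniformly in $n$. The same then holds for $T$. Since $\Tr_X(w_m^+w_m^{+*})=d_{m+1}/d_m$, we get $\varphi_{m+1,n}(T)=\varphi_{mn}(T)+O(q^m)$. By symmetry, $\varphi_{m,n+1}(T)=\varphi_{mn}(T)+O(q^n)$.
\end{proof}

Let $(\pi,\cH,\Omega)$ be the GNS-construction of the limit state. The space $\cH$ is graded by $\Z^2$ and $\pi$ annihilates the negligible operators. Ordering the signs as $+,-$, we write
$$\sA=\bigl(\pi(A_{rs})\bigr)=\begin{pmatrix}\al&\be\\ \ga&\de\end{pmatrix} \quad\text{and}\quad \sA^c=\begin{pmatrix}\de^*&-q^{-1}\ga^*\\ -q\be^*&\al^*\end{pmatrix} \; .$$
Then $\sA$ is a unitary on $\C^2 \ot \cH$, and $\sA^c$ is the matrix of $A^c$ by \eqref{eq.conj}. Since $a=a^*$, the following two matrices are self-adjoint:
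\begin{equation}\label{eq.aa}
\begin{split}
\sa&=\sA^{c*}\sA=\begin{pmatrix}\de\al-q\be\ga&\de\be-q\be\de\\ \al\ga-q^{-1}\ga\al&\al\de-q^{-1}\ga\be\end{pmatrix} \; , \\
\sa'&=\sA\sa\sA^*=\begin{pmatrix}\al\de-q^{-1}\be\ga&\be\al-q\al\be\\ \ga\de-q^{-1}\de\ga&\de\al-q\ga\be\end{pmatrix} \; .
\end{split}
\end{equation}
By \eqref{eq.bend}, the partial trace $\Tr_X$ of an endomorphism of $XK$ with matrix $(x_{rs})$ is represented by $q^{-1}x_{++}+qx_{--}$. Using $\sA\sA^*=1$, we get two expressions for $D$:
\begin{equation}\label{eq.D}
\begin{split}
2d\,\pi(D)&=q^{-1}\bigl(|\al-\de^*|^2+|\ga+q\be^*|^2\bigr)+q\bigl(|\be+q^{-1}\ga^*|^2+|\de-\al^*|^2\bigr) \\
&=2d-2\re\bigl(q^{-1}\de\al+q\,\al\de-\be\ga-\ga\be\bigr) \; .
\end{split}
\end{equation}

We let all these operators act diagonally on $\cH^2=\cH \oplus \cH$ as well. We write $\tr$ for the usual trace of finite rank operators and $\xi\eta^*$ for the rank one operator $\la\cdot,\eta\ra\xi$. For $2 \times 2$ matrices of finite rank operators, put
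$$\sB(V,V')=\sum_{r,s}rs\,\tr(V_{rs}V'_{-r,-s}) \; .$$
Let $\sN$ be the self-adjoint operator that multiplies vectors of degree $(m,n)$ by $n$.

\begin{proposition}\label{prop.hessian}
For all self-adjoint finite rank operators $y,z$ on $\C^2 \ot \cH^2$,
$$\tr(\sa y^2)+\tr(\sa'z^2)+2\re\sB(\sA y,z\sA) \geq 0 \; .$$
\end{proposition}
\begin{proof}
The main step is to show that, for every finite rank operator $y$ on $\C^2 \ot \cH$,
\begin{equation}\label{eq.Q}
Q(y):=\tr(\sa yy^*)+\tr(\sa y^*y)+2\re\sB(\sA y,\sA y^*) \geq 0 \; .
\end{equation}

For $Z : H_mLH_n \to H_mL'H_n$, let $[Z] : L \to L'$ be $\sqrt{d_md_n}$ times the partial trace of $Z$ over $H_m$ and $H_n$. It is characterized by
$$\Tr(T[Z])=\sqrt{d_md_n}\,\Tr\bigl((1 \ot T \ot 1)Z\bigr) \quad\text{for all}\quad T : L' \to L \; .$$
We use three properties of this operation.

(i) We have $T[Z]=[(1 \ot T \ot 1)Z]$ and $[Z]^*=[Z^*]$.

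(ii) View $Z : K_{m-s,n} \to K_{m,n+r}$ as a morphism $H_mXKH_n \to H_mKXH_n$, and $Z^*$ as a morphism $H_{m-s}XKH_{n+r} \to H_{m-s}KXH_{n+r}$. Then $[Z]^c=rs\,[Z^*]$. Indeed, $\Tr(T^*[Z]^c)=\Tr([Z]^*T^c)$ for all $T$, and we apply \eqref{eq.conj}.

(iii) Let $S : L_2 \to L_1$ be as in Lemma \ref{lem.circular}. Let $\xi : L_1 \to H_mL'H_n$ and $\eta : L_2 \to H_mLH_n$ belong to $\cM$, and let $\xi',\eta'$ be of the same kind, with indices $m',n'$. Then
$$\Tr\bigl([\xi'S\eta'^*]^*\,[\xi S\eta^*]\bigr)=\begin{cases}\Tr(\xi'^*\xi)\,\Tr(\eta^*\eta')&\text{if}\;\;(m,n)=(m',n') \; ,\\ 0&\text{otherwise.}\end{cases}$$
To see this, write $[\xi S\eta^*]=\sqrt{d_md_n}\;\tilde\xi(1 \ot S \ot 1)\tilde\eta^*$, where $\tilde\xi : H_mL_1H_n \to L'$ and $\tilde\eta : H_mL_2H_n \to L$ are the Frobenius transforms. By invariance, $E_{L_1}(\tilde\xi'^*\tilde\xi)$ belongs to $\TL(H_m,H_{m'}) \ot \TL(H_n,H_{n'})$. So it is zero unless the indices agree, and then it is the scalar $\Tr(\xi'^*\xi)/(d_md_n)$ by \eqref{eq.slice}. Now apply Lemma \ref{lem.circular}.b).

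Say that $y$ has \emph{offset} $\kappa \in \Z^2$ if each $y_{rs}$ has degree $\kappa+(s-r,0)$. Then $y^*$ has offset $-\kappa$ and $(\sA y)_{rs}$ has degree $\kappa+(s,r)$, while $\sa$ has offset $0$. So, $Q$ is additive over components with distinct offsets. By continuity in the Hilbert-Schmidt norm, it suffices to prove \eqref{eq.Q} for a finite sum $y=\sum_\iota\xi_\iota\eta_\iota^*$ of the following form. The vector $\xi_\iota$ has components $\pi(T_{\iota,s})\Omega$ with $T_{\iota,s} \in \cB$ of degree $p_\iota-(s,0)$ for some $p_\iota \in \Z^2$. The vector $\eta_\iota$ has components $\pi(T'_{\iota,s})\Omega$ with $T'_{\iota,s} \in \cB$ of degree $p_\iota-\kappa-(s,0)$.

Let $k$ be large. Put $L_1=K_{kk}$ and $L_2=K_{(k,k)+\kappa}$. Restricting the $T_{\iota,s}$ to $L_1$ and the $T'_{\iota,s}$ to $L_2$, we get morphisms $\xi_{\iota,k}$ and $\eta_{\iota,k}$. They have the same target $H_mXKH_n$, where $(m,n)=(k,k)+p_\iota$. Put $y_k=\sum_\iota[\xi_{\iota,k}S\eta_{\iota,k}^*]$. By Lemma \ref{lem.circular}.a), we may apply \eqref{eq.second} to $x=y_k+y_k^*$. The terms containing $S$ twice or $S^*$ twice vanish, so that
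$$\Tr(ay_ky_k^*)+\Tr(ay_k^*y_k)+2\re B(Ay_k,Ay_k^*) \geq 0 \; .$$
By (i), (ii) and (iii), the left hand side is given by the same sum of products of two inner products as $Q(y)$, with $\xi_{\iota,k},\eta_{\iota,k}$ in place of $\xi_\iota,\eta_\iota$ and with the inner products defined by $\Tr$. Dividing by $\dim L_1\dim L_2$ and letting $k \to \infty$, we obtain \eqref{eq.Q}.

Inequality \eqref{eq.Q} also holds on $\C^2 \ot \cH^2$, because $Q$ is the sum of its values on the four blocks of $y$. The symmetry $\Gamma=(-1)^\sN$ anticommutes with $\sA$ and commutes with $\sa$. Applying \eqref{eq.Q} to $y$ and to $\Gamma y$, we get
$$|\re\sB(\sA y,\sA y)| \leq \tr(\sa y^2) \quad\text{for}\quad y=y^* \; .$$
By polarization, $2|\re\sB(\sA y,\sA y')| \leq \tr(\sa y^2)+\tr(\sa y'^2)$ for self-adjoint $y,y'$. We take $y'=\sA^*z\sA$.
\end{proof}

\section{Almost invariant vectors}\label{sec.vectors}

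Our test operators will be built from a vector that is almost invariant under $\sA$. We also need to bound the state that this vector induces on $B_0$. Put
$$\cI=\bigoplus_m H_mXKH_m \quad\text{and}\quad \cO=\bigoplus_m H_mKXH_m \; .$$
Both objects are identified with $\bigoplus_{|m-n|=1}K_{mn}$. Let $\Sigma : \cO \to \cI$ be the resulting unitary and put
$$\tilde A=\bigoplus_m 1_{H_m} \ot A \ot 1_{H_m} : \cI \to \cO \; , \qquad W=\Sigma\tilde A \; .$$
The unitary $W$ is the restriction of the matrix $(A_{rs})$ to $\bigoplus_m K_{m-1,m} \oplus \bigoplus_m K_{m+1,m}$. Let $\cW$ be the von Neumann algebra on $\cI$ generated by $W$ and $B_0$. The next proof uses the regular half-braiding, see \cite{NY}.

\begin{lemma}\label{lem.homogeneous}
There is a normal state $\theta$ on $\cW$ such that $\Tr(1_{mn}T1_{mn})=d_md_n\,\theta(T)$ for all $T \in \cW$ and $|m-n|=1$. It extends $\tau$ and has $W$ in its centralizer.
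\end{lemma}
\begin{proof}
For $|k-m|=1$, write $v_{km}=v_k^{m-k} : H_m \to H_kX$ and $w_{km}=w_k^{m-k} : H_m \to XH_k$. Then $\Sigma=\sum v_{km} \ot 1_K \ot w_{mk}^*$. For $L=XK$ and for $L=KX$, the morphisms
$$w_{mk}^* \ot 1_L \ot v_{km} : XH_mLH_m \to H_kLH_kX$$
add up to unitaries $X\cI \to \cI X$ and $X\cO \to \cO X$, both denoted by $\sigma$. Clearly, $\sigma(1 \ot T)=(T \ot 1)\sigma$ for $T=\tilde A$ and for $T \in B_0$.

We check the same relation for $T=\Sigma$. Between the summands of index $m$ and $n$, its two sides are $\sum_k G_k \ot 1_K \ot G'_k$ and $\sum_k G'_k \ot 1_K \ot G_k$. Here, $k$ runs through the common neighbours of $m$ and $n$, and
$$G_k=(w_{kn}^* \ot 1)(1 \ot v_{km}) \; , \qquad G'_k=v_{nk}w_{mk}^*$$
are morphisms $XH_m \to H_nX$. We have $G_k=\sum_l M_{kl}G'_l$ with scalars $M_{kl}=v_{nl}^*G_kw_{ml}$. If $k \neq l$, then $|k-l|=2$ and $M_{kl}=1$ by the case $r=s$ of Lemma \ref{lem.recouple}. So, the matrix $M$ is symmetric and the two sides agree. Therefore, $\sigma(1 \ot T)=(T \ot 1)\sigma$ for all $T \in \cW$.

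Fix $T \in \cW$. Put $t(m,n)=\Tr(1_{mn}T1_{mn})/(d_md_n)$ if $m,n \geq 0$ and $|m-n|=1$, and $t(m,n)=0$ otherwise. The components of $\sigma$ lie in $\TL \ot 1_K \ot \TL$. So, $\sigma$ maps the sum of the copies of $K_{kl}$ in $X\cI$ onto the corresponding sum in $\cI X$. The trace of $1 \ot T$ on the copy of $K_{kl}$ in $XK_{k\pm1,l}$ is $d_kd_l\,t(k\pm1,l)$, and similarly on the other side. Hence,
$$t(k+1,l)+t(k-1,l)=t(k,l+1)+t(k,l-1) \quad\text{for all}\quad k,l \geq 0 \; .$$
Taking $(k,l)=(m+2,m)$, $(m,m+2)$ and $(0,0)$, we see that $t(m,n)$ is constant on $|m-n|=1$. This defines $\theta$. Because $W$ maps $K_{10}$ onto $K_{01}$, we get $\theta(W^*TW)=\theta(T)$.
\end{proof}

Let $\nu$ be the spectral measure of $W$ with respect to $\theta$. We show that $\nu$ cannot be too thin near $1$, because $1_X \ot W$ is close to an operator that contains a unilateral shift.

\begin{lemma}\label{lem.density}
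For $0<\eps<1$, the arc $I=\{\zeta \in \mathbb{T} \mid |\zeta-1| \leq 2\eps\}$ satisfies $\nu(I) \geq c\,\eps^{24}$.
\end{lemma}
\begin{proof}
Put $U=1_X \ot W$. Let $p$ and $p'$ be the projections onto $\bigoplus H_{m+1}XKH_m \subset X\cI$ and $\bigoplus H_{m+1}KXH_m \subset X\cO$. They are intertwined by $1 \ot \tilde A$.

The range of $p$ is the sum over $n \geq 0$ and $s=\pm1$ of the objects $K_{n+1+s,n}$, embedded in $XH_nXKH_n$ by $(w_n^+ \ot 1)v_{n+1}^s$. The range of $p'$ is the sum of the same objects, except for $K_{00}$, which corresponds to $(n,s)=(0,-1)$. The unitary $1 \ot \Sigma$ embeds these in $XH_nXKH_n$ by $(1 \ot v_n^s)w_{n+s}^+$. If we replace the latter embeddings by the former, $Up$ turns into an operator $V$ with
$$V^*V=p \quad\text{and}\quad VV^*=p-e \; ,$$
where $e$ is the projection onto $K_{00}$. Note that $\Tr(e)=1$. Put $\Theta=Up-V$ and let $e_n$ be the projection onto $XH_nXKH_n$. The operator $\Theta\Theta^*$ commutes with the $e_n$, and $\Theta\Theta^* \leq \sum_n 4d_n^{-2}e_n$ by Lemma \ref{lem.recouple}.

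Let $\chi$ be the spectral projection of $U$ for the arc $I$. We have $\Tr(e_n)=d^2d_n^2$ and, by Lemma \ref{lem.homogeneous}, $\Tr(\chi e_n)=d^2d_n^2\,\nu(I)$. Since $\sum d_n^{-2}<\infty$ and $e \leq e_0$,
\begin{equation}\label{eq.L4}
\|\Theta\|_4 \leq C \; , \qquad \|\chi\Theta\|_4^4 \leq \Tr\bigl(\chi(\Theta\Theta^*)^2\bigr) \leq C\nu(I) \; , \qquad \|\chi e\|_2^2 \leq C\nu(I) \; .
\end{equation}

Let $\ell \geq 2$ and $\kappa=(1-1/\ell)^{1/2}$, so that $(1-\kappa)^{-1} \leq 2\ell$. For $z \in \mathbb{T}$, put
$$\xi_z=\sum_{k \geq 0}(\kappa\overline z)^kV^ke \quad\text{and}\quad \eta_z=(1-\kappa\overline zU)\xi_z=e-\kappa\overline z\,\Theta\xi_z \; .$$
The $V^ke$ have orthogonal ranges. So, $\xi_z^*\xi_z=\ell e$ and $\|\xi_z\|_2=\|\xi_z\|_4=\sqrt\ell$. Also, $G=\sum_k\kappa^{2k}V^keV^{*k}$ satisfies $\|G\|_2^2 \leq \ell$. Hence, for the normalized Haar measure,
$$\int_{\mathbb{T}}\|\Theta\xi_z\|_2^2\,dz=\Tr(\Theta^*\Theta G) \leq \|\Theta\|_4^2\,\|G\|_2 \leq C\sqrt\ell \; .$$
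We can therefore choose $z$ with $|z-1| \leq \eps$ and $\|\eta_z\|_2^2 \leq C\sqrt\ell/\eps$. For $\zeta \notin I$, we have $|1-\kappa\overline z\zeta| \geq \eps/2$. So,
$$\|(1-\chi)\xi_z\|_2^2 \leq C\eps^{-3}\sqrt\ell \; .$$
Take for $\ell$ a sufficiently large constant multiple of $\eps^{-6}$, such that the right hand side is at most $\ell/2$. Then, by \eqref{eq.L4},
$$\sqrt{\ell/2} \leq \|\chi\xi_z\|_2 \leq 2\ell\,\|\chi\eta_z\|_2 \leq 2\ell\bigl(\|\chi e\|_2+\|\chi\Theta\|_4\|\xi_z\|_4\bigr) \leq C\ell^{3/2}\nu(I)^{1/4} \; .$$
We conclude that $\nu(I) \geq c\,\ell^{-4}$.
\end{proof}

\begin{proposition}\label{prop.vector}
For all small $\eps>0$, there is a unit vector $\psi=(f,g)$ in $\C^2 \ot \cH^2$ such that
\begin{enumerate}
\item $\|\sA\psi-\psi\| \leq C\eps$,
\item $\la f,g\ra=0$ and $\bigl|\,\|f\|^2-\|g\|^2\bigr| \leq C\eps$,
\item $\la\pi(b)\psi,\psi\ra \leq C\eps^{-50}\,\tau(b)$ for all positive $b \in B_0$.
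\end{enumerate}
\end{proposition}
\begin{proof}
Put $\psi_0=(\Omega,0) \in \C^2 \ot \cH$. Apply Lemma \ref{lem.homogeneous} on $K_{m-1,m}$ and let $m \to \infty$. We find that the joint distribution of $\sA$ and $\pi(B_0)$ in the vector $\psi_0$ equals that of $W$ and $B_0$ under $\theta$. Let $\phi \in C(\mathbb{T})$. Since $\phi(W)$ lies in the centralizer of $\theta$,
\begin{equation}\label{eq.bounded}
\la\pi(b)\phi(\sA)\psi_0,\phi(\sA)\psi_0\ra \leq \|\phi\|_\infty^2\,\tau(b) \quad\text{for}\quad b \geq 0 \; .
\end{equation}
The first component of $\phi(\sA)\psi_0$ only involves the degrees $(n,n)$ and the second only the degrees $(n+2,n)$. So, the two components are orthogonal.

For $j \geq 1$, the part of $\phi(\sA)\psi_0$ on which $\sN=-j$ has norm at most $Cq^j\|\phi\|_\infty$. It suffices to check this for a Laurent polynomial $\phi$. With $1_m$ the identity of $H_mXKH_m$, the square of this norm is then
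$$\lim_m\frac{\Tr\bigl(1_{m-j}\,\phi(W)\,1_{m-1,m}\,\phi(W)^*\bigr)}{d_{m-1}d_m} \leq \|\phi\|_\infty^2\,\lim_m\frac{d\,d_{m-j}^2}{d_{m-1}d_m} \; .$$
It follows that, when $\psi'=\phi(\sA)\psi_0$ lies in the domain of $\sN$,
\begin{equation}\label{eq.level}
\la\sN\psi',\psi'\ra \geq -C\,\|\phi\|_\infty\,\|\psi'\| \; .
\end{equation}

Put $\ell=\eps^{-25}$, $\kappa=(1-1/\ell)^{1/2}$ and $\phi_z(\zeta)=(1-\kappa\overline z\zeta)^{-1}$. Then $\|\phi_z\|_\infty \leq 2\ell$ and $|\phi_z|^2/\ell$ is the Poisson kernel. For small $\eps$ and $\zeta \in I$, the integral of $|\phi_z(\zeta)|^2$ over the arc $|z-1| \leq 3\eps$ is therefore at least $\ell/2$. By Lemma \ref{lem.density}, there is a point $z$ on this arc with $\int|\phi_z|^2\,d\nu \geq c\,\eps^{-2}$. Put
$$\psi_1=\phi_z(\sA)\psi_0 \quad\text{and}\quad \psi_2=\phi_z(\sA)^*\psi_0 \; .$$
These vectors lie in the domain of $\sN$ and have the same norm $n_0 \geq c/\eps$. They satisfy
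$$\kappa\overline z\,\sA\psi_1=\psi_1-\psi_0 \quad\text{and}\quad \kappa z\,\sA^*\psi_2=\psi_2-\psi_0 \; .$$
In particular, $\|\sA\psi_k-\psi_k\| \leq C\eps n_0$ for $k=1,2$.

Let $\sJ=\operatorname{diag}(1,-1)$. Because $A_{rs}$ has degree $(s,r)$, we have $\sJ=\sN-\sA\sN\sA^*$. As $\sN\psi_0=0$, we get
$$\la\sJ\sA\psi_1,\sA\psi_1\ra=(\kappa^{-2}-1)\la\sN\psi_1,\psi_1\ra \; , \qquad \la\sJ\psi_2,\psi_2\ra=-(\kappa^{-2}-1)\la\sN\psi_2,\psi_2\ra \; .$$
Since $\kappa^{-2}-1 \leq 2/\ell$, it follows from \eqref{eq.level} that
$$\la\sJ\psi_1,\psi_1\ra \geq -C\eps n_0^2 \quad\text{and}\quad \la\sJ\psi_2,\psi_2\ra \leq C\eps n_0^2 \; .$$
So, for a suitable $t \in [0,1]$, the unit vector $\psi=n_0^{-1}\bigl(\sqrt t\,\psi_1 \oplus \sqrt{1-t}\,\psi_2\bigr)$ satisfies $|\la\sJ\psi,\psi\ra| \leq C\eps$. This gives a) and b), and c) follows from \eqref{eq.bounded}.
\end{proof}

\section{Existence of an invariant connection}\label{sec.existence}

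Take $\psi=(f,g)$ as in Proposition \ref{prop.vector}. For an operator $T$ on $\cH$, write
$$\la T\ra_f=\re\la Tf,f\ra \; , \qquad \la T\ra_g=\re\la Tg,g\ra \; , \qquad \la T\ra=\la T\ra_f+\la T\ra_g \; .$$

\begin{lemma}\label{lem.flat}
We have $\la\pi(D)\ra \leq C\eps$. Each of the operators $\al-1$, $\de-1$, $\be$ and $\ga$ maps $f$ and $g$ to vectors of norm at most $C\eps^{1/4}$.
\end{lemma}
\begin{proof}
We write $\approx$ for equality up to an error of at most $C\eps$. From $\sA\psi \approx \psi$ and $\sA^*\psi \approx \psi$, we get
\begin{equation}\label{eq.eigen}
\be g \approx (1-\al)f \; , \quad \ga f \approx (1-\de)g \; , \quad \ga^*g \approx (1-\al^*)f \; , \quad \be^*f \approx (1-\de^*)g \; .
\end{equation}
Define
$$J=\la1-\al\ra_f+\la1-\de\ra_g \quad\text{and}\quad J'=\la\al-\al^2\ra_f+\la\de-\de^2\ra_g \; .$$
Both terms of $J$ are non-negative. We first establish three relations. By \eqref{eq.eigen},
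\begin{equation}\label{eq.one}
\la\be\ga\ra_f+\la\ga\be\ra_g \approx \la(1-\de)^2\ra_g+\la(1-\al)^2\ra_f=J-J' \; .
\end{equation}
Next, using \eqref{eq.eigen} and $\al^*\al+\ga^*\ga=\ga\ga^*+\de\de^*=1$,
\begin{align*}
2(J-J')&\leq\|(1-\al)f\|^2+\|(1-\de)g\|^2+\|(1-\al^*)f\|^2+\|(1-\de^*)g\|^2\\
&\approx\|(1-\al)f\|^2+\|\ga f\|^2+\|\ga^*g\|^2+\|(1-\de^*)g\|^2=2J \; .
\end{align*}
Hence,
\begin{equation}\label{eq.two}
J' \geq -C\eps \; .
\end{equation}
Finally, \eqref{eq.aa} and \eqref{eq.eigen} give
\begin{align*}
\re\la(\sa+\sa')_{+-}\,g,f\ra&\approx\la\de\ra_f+\la\al\ra_g-\la\de\al\ra-qJ' \; ,\\
\re\la(\sa+\sa')_{-+}\,f,g\ra&\approx\la\de\ra_f+\la\al\ra_g-\la\al\de\ra-q^{-1}J' \; .
\end{align*}
The left hand sides are equal, because $\sa+\sa'$ is self-adjoint. So, $\la\de\al-\al\de\ra \approx (q^{-1}-q)J'$. We combine this with the second line of \eqref{eq.D} and the identity
$$d\,(\de\al+\al\de)=2(q^{-1}\de\al+q\,\al\de)-(q^{-1}-q)(\de\al-\al\de) \; .$$
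Since $(q^{-1}-q)^2=d^2-4$, we obtain
\begin{equation}\label{eq.three}
\bigl\la\de\al+\al\de-\tfrac2d(\be\ga+\ga\be)\bigr\ra \approx 2-2\la\pi(D)\ra-\bigl(d-\tfrac4d\bigr)J' \; .
\end{equation}

Put $c_1=\sqrt{2/(qd)}$ and $c_2=\sqrt{2q/d}$. We apply Proposition \ref{prop.hessian} to
$$y=\begin{pmatrix}c_1ff^*&fg^*\\ gf^*&c_2gg^*\end{pmatrix} \quad\text{and}\quad z=\begin{pmatrix}-c_2gg^*&fg^*\\ gf^*&-c_1ff^*\end{pmatrix} \; ,$$
and call $\cE \geq 0$ the left hand side of its inequality. Since $f \perp g$ and $\|f\|^2 \approx \|g\|^2 \approx 1/2$, we have
\begin{align*}
2\tr(\sa y^2)&\approx(1+c_1^2)\la\sa_{++}\ra_f+(1+c_2^2)\la\sa_{--}\ra_g\\
&\qquad+2c_1\re\la\sa_{+-}g,f\ra+2c_2\re\la\sa_{-+}f,g\ra \; ,\\
2\tr(\sa'z^2)&\approx\la\sa'_{++}+c_1^2\sa'_{--}\ra_f+\la\sa'_{--}+c_2^2\sa'_{++}\ra_g \; ,\\
-2\sB(\sA y,z\sA)&\approx\la\al(\al f+c_2\be g),f\ra+c_2\la\al(\ga f+c_2\de g),g\ra\\
&\qquad+c_1\la\de(c_1\al f+\be g),f\ra+\la\de(c_1\ga f+\de g),g\ra \; .
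\end{align*}
Inserting \eqref{eq.aa} and using $qc_1^2=q^{-1}c_2^2=2/d$, we arrive at
\begin{align*}
2\cE&\approx\bigl\la\de\al+\al\de-\tfrac2d(\be\ga+\ga\be)\bigr\ra-d\bigl(\la\be\ga\ra_f+\la\ga\be\ra_g\bigr)-2\bigl(\la\al^2\ra_f+\la\de^2\ra_g\bigr)\\
&\qquad-2c_1\re\bigl(q\la\be\de g,f\ra+\la\de\ga f,g\ra\bigr)-2c_2\re\bigl(q^{-1}\la\ga\al f,g\ra+\la\al\be g,f\ra\bigr) \; .
\end{align*}
Put $x=\sqrt{2+4/d}$. Then $c_1(1+q)=c_2(1+q^{-1})=x$. So, by \eqref{eq.eigen}, the second line is $\approx-2xJ'$. Further, $\la\al^2\ra_f+\la\de^2\ra_g=1-J-J'$. Together with \eqref{eq.one} and \eqref{eq.three}, this gives
$$0 \leq 2\cE \approx -2\la\pi(D)\ra-(d-2)J-x(2-x)J' \; .$$
Because $d>2$, we have $0<x<2$. In view of \eqref{eq.two}, we conclude that $\la\pi(D)\ra \leq C\eps$ and $J \leq C\eps$.

As $\al$ and $\de$ are contractions, the bound on $J$ shows that $(1-\al)f$, $(1-\al^*)f$, $(1-\de)g$ and $(1-\de^*)g$ have norm at most $C\sqrt\eps$. By the first line of \eqref{eq.D}, the same holds for $(\de-\al^*)f$ and $(\al-\de^*)g$. This proves the statement for $\al-1$ and $\de-1$. For $\be$ and $\ga$, use $\be^*\be=1-\de^*\de$ and $\ga^*\ga=1-\al^*\al$.
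\end{proof}

So, the defect is small in the state defined by $\psi$. It remains to convert this state into a corner of $K$.

\begin{proof}[Proof of Theorem \ref{thm.connection}]
By Proposition \ref{prop.vector}.c), there is an $h \in B_0$ with
$$0 \leq h \leq C\eps^{-50} \quad\text{and}\quad \tau(hb)=\la\pi(b)\psi,\psi\ra \quad\text{for all}\quad b \in B_0 \; .$$
Define $\Psi(b)=d^{-1}\Tr_X(A^*(b \ot 1)A)$ for $b \in B_0$. Then
$$\pi(\Psi(b))=d^{-1}\sum_{r,s}q^{-s}\,\pi(A_{rs}^*\,b\,A_{rs}) \; .$$
So, Lemma \ref{lem.flat} implies that
\begin{equation}\label{eq.harmonic}
\tau(hD) \leq C\eps \quad\text{and}\quad |\tau(h\Psi(b))-\tau(hb)| \leq C\eps^{1/4}\|b\| \; .
\end{equation}

We use Connes' joint distribution trick \cite{C1}. Let $\lambda$ be the compactly supported probability measure on $[0,\infty)^2$ determined by
$$\int G(x)G'(y)\,d\lambda(x,y)=d^{-1}\Tr\bigl(A(1 \ot G(h))A^*\,(G'(h) \ot 1)\bigr)$$
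for bounded Borel functions $G,G'$. Both marginals of $\lambda$ equal the distribution of $h$. Taking $b=\log(1+h)$ in \eqref{eq.harmonic}, we get
$$\int(1+x)\log\frac{1+x}{1+y}\,d\lambda(x,y)=\tau(hb)-\tau(h\Psi(b)) \leq C\eps^{1/4}\log(1/\eps) \; .$$
The functions $(1+x)/2$ and $(1+y)/2$ are probability densities for $\lambda$. By Pinsker's inequality, $\int|x-y|\,d\lambda \to 0$ as $\eps \to 0$.

Let $p_t$ be the spectral projection of $h$ for $(t,\infty)$. Then $\int_0^\infty\tau(p_t)\,dt=1$ and
$$\int_0^\infty\Bigl(\|A(1 \ot p_t)-(p_t \ot 1)A\|_2^2+2d\,\tau(p_tD)\Bigr)dt=d\int|x-y|\,d\lambda+2d\,\tau(hD) \; .$$
The right hand side tends to zero with $\eps$. So, for every $\eta>0$, there is a non-zero projection $p \in B_0$ with
$$\|A(1 \ot p)-(p \ot 1)A\|_2^2+\|(A-A^c)(1 \ot p)\|_2^2 \leq \eta\,\tau(p) \; .$$

Let $K'$ be the range of $p$ and put $A_0=(p \ot 1)A(1 \ot p) : XK' \to K'X$. Since $A_0^c=(p \ot 1)A^c(1 \ot p)$, we have
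$$\|A_0-A_0^c\|_2^2 \leq \eta\dim K' \quad\text{and}\quad \Tr(1_{XK'}-A_0^*A_0) \leq \eta\dim K' \; .$$
The kernels of $A_0$ and $A_0^*$ are objects of $\cM$ of the same dimension. By Lemma \ref{lem.circular}, the polar part of $A_0$ extends to a unitary $A' : XK' \to K'X$ in an invariant system on $K'$. It satisfies
$$\|A'-A_0\|_2^2=\Tr\bigl((1-|A_0|)^2\bigr) \leq \eta\dim K' \; .$$
Hence, $\dft(A') \leq 9\eta$. As $\eta$ is arbitrary and $A$ minimizes the defect, $\dft(A)=0$. So, $A$ is a connection.
\end{proof}

\end{document}
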